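\documentclass[10pt,letterpaper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\heading}[1]{\bigskip\centerline{\underline{#1}.}\medskip}
\begin{document}

\centerline{\textbf{Floer Simple Knots of Tunnel Number One in Lens Spaces}}
\medskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Baker, Grigsby and Hedden conjectured that a knot in a lens space whose knot Floer homology is as small as possible must be a simple knot. We prove this for all knots of tunnel number one.
\end{abstract}

We determine the tunnel-number-one knots in lens spaces which have the smallest possible knot Floer homology. Throughout, Floer homology is taken over $\mathbb F=\mathbb Z/2$, and $L=L(p,q)$ with $p\geq 2$.

\underline{Theorem 1}.
Let $K$ be a knot in $L$ whose exterior has a Heegaard splitting of genus two. If $\dim\widehat{HFK}(L,K)=p$, then $K$ is a simple knot.

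\underline{Remark}.
A knot is \underline{simple} if it bounds a disk, or is the union of an arc in each of the two meridian disks of the standard genus one diagram of $L$. Every knot in $L$ has $\dim\widehat{HFK}\geq p$, and it is \underline{Floer simple} if equality holds. Simple knots are Floer simple.

The converse is Conjecture 1.5 of [B,G,H]; see also [H] and [R]. By [H], [R] and [G], it implies the Berge conjecture on lens space surgeries in $S^3$. Hedden [H] proved it for 1-bridge knots. This extends the theorem of Berge [Be] that a 1-bridge knot with an $S^3$ surgery is simple. Li, Moriah and Pinsky [L,M,P] proved the Berge conjecture for tunnel-number-one knots in $S^3$, and its analogue in the sum of $S^1\times S^2$ with a lens space. Their theorem concerns knots in $L$ which have one of these special surgeries. Results for knots of small genus are in [Ba] and [B,S], and a recent account of the conjecture is in [G,L,L]. Theorem 1 makes no assumption on bridge number, genus or surgeries.

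Here is a consequence for Dehn filling. A knot is \underline{doubly primitive} if it lies on a genus two Heegaard surface and crosses a meridian disk of each handlebody exactly once.

\underline{Theorem 2}.
Let $M$ be a compact orientable 3-manifold of Heegaard genus two whose boundary is a torus. Suppose that $M(\mu)$ is a lens space, and that $\mu$ is an interior point of the set of L-space slopes of $M$. Then the core of $M(\mu)$ is simple, and the core of every filling at distance one from $\mu$ is doubly primitive. In particular, this holds if $M$ is hyperbolic and has three lens space fillings, of which $M(\mu)$ has the largest order.

\underline{Proof}.
By [R,R], the core of the filling along an interior L-space slope is Floer simple. So it is simple by Theorem 1. A simple knot has a 1-bridge position, and the dual of an integer surgery on such a knot is doubly primitive [Be, proof of Theorem 2].

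In the last case the three slopes are at mutual distance one [C,G,L,S], so we can write them as $\mu_1$, $\mu_2$ and $\mu=\mu_1+\mu_2$. Since $M(\mu)$ has the largest order, its order is the sum of the other two. Repeated use of [O,S3, Proposition 2.1] shows that every slope $a\mu_1+b\mu_2$ with $a,b\geq0$ is an L-space slope. Q.E.D.

The knots in Theorem 1 correspond to nonseparating disks in a genus two handlebody. We show that the dimension of knot Floer homology is a convex function on the complex of these disks. A Floer simple knot can therefore be reached from a standard spine of the handlebody by moves which involve only Floer simple knots. We then show that each such move can be seen in the genus one diagram.

The argument depends on the handlebody having genus two. We do not prove the conjecture for knots of larger tunnel number.

\heading{Definitions and Background}

Let $(\Sigma,\alpha,\beta)$ be a Heegaard diagram of a rational homology sphere $Y$. Cutting each handlebody along its disks gives two balls, the $\alpha$-ball and the $\beta$-ball. Given two or three base points in $\Sigma-\alpha-\beta$, take the cone on them in each ball. This gives a knot $K(u,v)$ or a theta graph $\Theta(u,v,w)$. We name each edge of the graph after the base point on it. We need three standard facts.

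(A) Given any finite set of base points, let $C$ be the free module on the usual generators over the polynomial ring with one variable for each base point. In its differential, a holomorphic disk $\phi$ has weight $\prod_u u^{n_u(\phi)}$. Set some variables equal to $0$ and the rest equal to $1$. If just $u$ is set to $0$, the homology is $\widehat{HF}(Y)$. If $u,v$ are, it is $\widehat{HFK}(Y,K(u,v))$ [O,S2]. If $u,v,w$ are, it is the sutured Floer homology of the exterior of $\Theta(u,v,w)$, with one meridional suture on each edge [J1]. We write $r(K)$ and $r(\Theta)$ for the last two dimensions. They are isotopy invariants. For a link, $r$ denotes the dimension of the sutured Floer homology of the exterior, with two meridional sutures on each component.

(B) Each base point $u$ assigns to a generator $x$ a spin$^c$ structure $\s_u(x)$ and a rational grading $\gr_u(x)$ [O,S1]. The difference $\s_u(x)-\s_v(x)$ is Poincar\'e dual to $K(u,v)$, with a fixed orientation convention. Any two generators $x,y$ are connected by a domain $D$ with rational coefficients, and
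\[
\gr_u(x)-\gr_u(y)=\operatorname{ind}(D)-2n_u(D),
\]
where $\operatorname{ind}(D)$ does not depend on $u$ [L,L]. The space $\widehat{HF}(L,\s)$ has dimension one, and its grading is denoted by $d(\s)$.

(C) Three surgeries on a knot in a balanced sutured manifold, with slopes at mutual distance one, are related by an exact triangle [G,W]. Decomposing along a product annulus, whose boundary curves are homologically essential in $R_+$ and $R_-$, replaces sutured Floer homology by a direct summand [J2, Theorem 1.3]. Adding two parallel copies of a suture doubles its dimension [J3, Section 9].

Now let $Y=H\cup H'$ be a genus two Heegaard splitting. Disks in $H$ are taken up to isotopy. For a nonseparating disk $\tau$, let $K(\tau)$ be the core of the solid torus obtained by cutting $H$ along $\tau$, and put $r(\tau)=r(K(\tau))$.

A \underline{triple} is a set of three disjoint, nonparallel, nonseparating disks. It is dual to a theta graph spine of $H$, and the three knots in this spine are the knots of the three disks. The triples are the triangles of a 2-complex $\mathcal D$ whose vertices are the nonseparating disks. Any two triangles of $\mathcal D$ are joined by a sequence of triangles in which consecutive ones share an edge [C,M].

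Fix an edge $\{\lambda,\rho\}$ of $\mathcal D$. Cutting $H$ along $\lambda$ and $\rho$ gives a ball $B$, and turns $\partial H$ into a four-holed sphere $P$ with boundary circles $\lambda^\pm,\rho^\pm$. A \underline{slope} is a disk in $B$ whose boundary lies in $P$ and separates these circles into two pairs. Two slopes are \underline{adjacent} if their boundaries meet minimally in two points. The slopes are the vertices of the Farey tessellation. The three slopes of a Farey triangle pair the circles in three different ways, so exactly one of them separates $H$. The nonseparating slopes are the disks which complete $\{\lambda,\rho\}$ to a triple.

For any slope $\kappa$, let $K(\kappa)$ be the union of the cores of the two 1-handles of $H$ with two unknotted arcs in $B$, one on each side of $\kappa$. This agrees with the earlier definition if $\kappa$ is nonseparating, and we then put $N(\kappa)=r(\kappa)$. Otherwise $K(\kappa)$ is a link of two components, and we put $N(\kappa)=r(K(\kappa))/2$.

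A function $\varphi$ on the vertices of a 2-complex is \underline{convex} if
\[
\varphi(\xi)+\varphi(\eta)\geq 2\max\{\varphi(\kappa),\varphi(\kappa')\}
\]
whenever $\{\kappa,\kappa',\xi\}$ and $\{\kappa,\kappa',\eta\}$ are distinct triangles. A \underline{strip} is a sequence of distinct triangles $t_1,\dots,t_m$, with $m\geq2$, such that $t_i$ and $t_{i+1}$ share an edge $e_i$, and $e_i\neq e_{i+1}$. Its \underline{ends} are the vertex of $t_1$ not on $e_1$ and the vertex of $t_m$ not on $e_{m-1}$.

\underline{Lemma 1}.
The maximum of a convex function on the vertices of a strip is attained at an end.

\underline{Proof}.
Every other vertex lies on some $e_i$. If the maximum is attained on $e_i$, convexity shows that it is also attained at the third vertex of $t_{i+1}$. That vertex is an end or lies on $e_{i+1}$. Repeat. Q.E.D.

\heading{A diagram with four base points}

Let $\sigma$ and $\tau$ be adjacent nonseparating slopes for $\{\lambda,\rho\}$. Label the circles so that $\sigma$ pairs $\rho^+$ with $\lambda^+$. Then $\tau$ pairs $\rho^+$ with $\lambda^-$. Choose disjoint arcs $A$ and $A'$ in $P$, where $A$ runs from $\rho^+$ to $\lambda^+$ and misses $\partial\sigma$, while $A'$ runs from $\lambda^-$ to $\rho^+$, misses $\partial\tau$ and crosses $\partial\sigma$ once. Join $A$ to $A'$ across $\partial\lambda$, and extend both free ends slightly across $\partial\rho$. This gives an embedded arc $\delta$ in $\partial H$.

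Put four base points on $\delta$ so that, moving along it, we meet
\[
z_1,\quad \partial\rho,\quad w_1,\quad \partial\lambda,\quad z_2,\quad \partial\rho,\quad w_2
\]
in this order. Take $w_1\in A$ and $z_2\in A'$ close to $\partial\lambda$. Let $\beta=\{\partial\lambda,\partial\rho\}$, and let $\alpha=\{\alpha_1,\alpha_2\}$ bound a complete set of disks for $H'$. Since $\delta$ is an embedded arc, we may isotope $\alpha$ off it.

\underline{Lemma 2}.
Up to isotopy,
\[
K(z_1,z_2)=K(\sigma),\quad K(w_1,w_2)=K(\tau),\quad K(w_1,z_2)=K(z_1,w_2)=K(\rho).
\]
The last two knots are homologous when oriented along $\delta$. The graph $\Theta(w_1,z_1,z_2)$ is the spine dual to $\{\lambda,\rho,\sigma\}$, and its edge $w_1$ is dual to $\sigma$.

\underline{Proof}.
Since $\delta$ misses $\alpha$, the part of each knot in the $\alpha$-ball can be moved onto a subarc of $\delta$. The part in $B$ can be moved onto any arc in $P$ with the same endpoints.

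For $K(z_1,z_2)$, choose this second arc to miss $\partial\sigma$. We get a simple closed curve on $\partial H$ which misses $\partial\sigma$ and crosses $\partial\lambda$ once. Such a curve is isotopic to $K(\sigma)$. The same argument applies to $K(w_1,w_2)$ and $\tau$, and to $K(w_1,z_2)$ and $\rho$. For $K(z_1,w_2)$, choose the second arc parallel to $\rho^-$, and then push it across $\partial\rho$. The resulting curve misses $\partial\rho$ and crosses $\partial\lambda$ once, in the same direction as $K(w_1,z_2)$.

Finally, $\Theta(w_1,z_1,z_2)$ is the union of the subarc from $z_1$ to $z_2$ with a cone in $B$. Put the cone point on the same side of $\sigma$ as $z_1$ and $z_2$, and push the subarc into $H$. The edges $w_1,z_1,z_2$ then cross $\sigma,\rho,\lambda$ respectively, once each, and the graph meets each complementary ball in an unknotted tripod. Q.E.D.

The two points of $\delta\cap\partial\rho$ divide $\partial\rho$ into arcs $\rho_0$ and $\rho_1$. For a generator $x$, put $\varepsilon(x)=i$ if $x$ has a point on $\rho_i$. Let $D$ be a rational domain from $x$ to $y$. The multiplicities of $\partial D$ at the two points of $\delta\cap\partial\rho$ are $n_{w_1}-n_{z_1}$ and $n_{z_2}-n_{w_2}$. Along $\partial\rho$, this multiplicity changes only at the points of $x$ and $y$. So, with the arcs suitably numbered,
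\begin{equation}
(n_{w_1}+n_{w_2}-n_{z_1}-n_{z_2})(D)=\varepsilon(y)-\varepsilon(x).
\end{equation}
By (B), it follows that
\begin{equation}
\gr_{w_1}+\gr_{w_2}-\gr_{z_1}-\gr_{z_2}=2\varepsilon+\text{constant}.
\end{equation}

Every nonzero entry of the differential of $C$ is a monomial, determined by the four gradings of the two generators. Cancel entries equal to $1$ until none remain. We obtain a homotopy equivalent \underline{reduced complex}, free on a subset of the generators, with the same gradings and spin$^c$ structures. Each cancelled pair has equal values of $\varepsilon$ and opposite intersection signs. Let $n$ be the number of remaining generators, and let $C_i$ be the $\mathbb F$-span of those with $\varepsilon=i$.

By (2), the exponents in the reduced differential still satisfy (1). Its linear part is therefore $w_1W_1+w_2W_2+z_1Z_1+z_2Z_2$, where
\[
W_1,W_2\colon C_0\to C_1,\qquad Z_1,Z_2\colon C_1\to C_0.
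\]

\underline{Lemma 3}.
For $i,j\in\{1,2\}$,
\begin{align*}
r(\sigma)&=n-2\rk(W_1+W_2),\\
r(\tau)&=n-2\rk(Z_1+Z_2),\\
r(\Theta(w_1,z_1,z_2))&=n-2\rk W_2,\\
r(K(w_i,z_j))&\leq n-2\rk W_{3-i}-2\rk Z_{3-j}.
\end{align*}

\underline{Proof}.
Since $\varepsilon$ takes only the values $0$ and $1$, equation (1) shows that a term which involves only the $w$'s, or only the $z$'s, is linear. The three equalities now follow from (A) and Lemma 2.

For the inequality, set $w_i=z_j=0$ and set both of the other variables equal to $t$. Call the resulting matrix $\partial(t)$. The exponents are determined by differences of gradings, so $\partial(t)$ is obtained from $\partial(1)$ by multiplying rows and columns by rational powers of $t$. Hence the two matrices have the same rank. The matrix $t^{-1}\partial(t)$ has polynomial entries, and its value at $t=0$ is $W_{3-i}+Z_{3-j}$. These two maps go in opposite directions between $C_0$ and $C_1$. Thus $\rk\partial(1)\geq\rk W_{3-i}+\rk Z_{3-j}$. Q.E.D.

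\underline{Lemma 4}.
If $\sigma$ and $\tau$ are adjacent nonseparating slopes for $\{\lambda,\rho\}$, then $r(\sigma)+r(\tau)\geq2\max\{r(\lambda),r(\rho)\}$.

\underline{Proof}.
Add the inequalities of Lemma 3 for $K(w_1,z_2)$ and $K(w_2,z_1)$. Both knots are $K(\rho)$, so
\[
2r(\rho)\leq 2n-2(\rk W_1+\rk W_2)-2(\rk Z_1+\rk Z_2)\leq r(\sigma)+r(\tau).
\]
The same construction with $\lambda$ and $\rho$ exchanged bounds $2r(\lambda)$. Q.E.D.

\heading{Convexity}

To remove the adjacency hypothesis from Lemma 4, we first work in the Farey tessellation of one edge $\{\lambda,\rho\}$.

\underline{Lemma 5}.
The function $N$ is convex on the Farey tessellation.

\underline{Proof}.
Let $\{\kappa,\kappa',\xi\}$ and $\{\kappa,\kappa',\eta\}$ be distinct Farey triangles. By symmetry it is enough to show that $N(\xi)+N(\eta)\geq2N(\kappa)$. The slopes $\xi$ and $\eta$ differ by a Dehn twist about $\partial\kappa$. So $K(\xi)$ and $K(\eta)$ have the same number $\ell$ of components. Give the curve $\partial\kappa$, which misses $K(\xi)$, the framing of $\partial B$. One of the surgeries $\pm1$ on it changes $K(\xi)$ into $K(\eta)$. Let $X$ be the result of $0$-surgery on it in the sutured exterior of $K(\xi)$. The exact triangle gives
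\[
\dim SFH(X)\leq 2^{\ell-1}\bigl(N(\xi)+N(\eta)\bigr).
\]

The $0$-surgery on $Y$ is the union of two pieces, obtained by adding a 2-handle along $\partial\kappa$ to $B$ and to its complement. The first piece is $S^2\times I$. Because $\xi$ is adjacent to $\kappa$, the link meets this piece in two vertical arcs. The second piece is the pair $(Y,K(\kappa))$ with two balls removed, each of which met $K(\kappa)$ in an unknotted arc.

Thus $X$ contains an annulus with meridional boundary, and cutting along it gives the exterior of $K(\kappa)$. Position the sutures so that one boundary curve of the annulus is in $R_+$ and the other is in $R_-$. Decomposing along it creates one new suture on each of its two copies. We obtain the exterior of $K(\kappa)$ with $2\ell+2$ meridional sutures, a positive even number on each boundary torus. By (C), its sutured Floer homology has dimension $2^\ell N(\kappa)$, and this is at most $\dim SFH(X)$. Q.E.D.

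\underline{Lemma 6}.
Let $\sigma$ and $\tau$ be distinct nonseparating slopes for $\{\lambda,\rho\}$. There are nonseparating slopes $\sigma=\sigma_0,\sigma_1,\dots,\sigma_m=\tau$, each adjacent to the next, such that $r(\sigma_i)\leq\max\{r(\sigma),r(\tau)\}$ for every $i$.

\underline{Proof}.
If $\sigma$ and $\tau$ are not already adjacent, they are the ends of a strip of Farey triangles. Each triangle has two nonseparating vertices, and consecutive triangles have a nonseparating vertex in common. So the strip contains a path of nonseparating slopes from $\sigma$ to $\tau$. Apply Lemmas 1 and 5. Q.E.D.

\underline{Theorem 3}.
For every genus two Heegaard splitting of a rational homology sphere, the function $r$ is convex on $\mathcal D$.

\underline{Proof}.
Let $\{\lambda,\rho,\sigma\}$ and $\{\lambda,\rho,\tau\}$ be distinct triples, named so that $r(\sigma)\leq r(\tau)$. By Lemmas 6 and 4,
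\[
r(\sigma)+r(\tau)\geq r(\sigma_0)+r(\sigma_1)\geq2\max\{r(\lambda),r(\rho)\}.
\]
Q.E.D.

\underline{Remark}.
The proof of Lemma 5 follows the derivation of the skein sequence in [O,S2]. For tangles in $S^3$, this kind of convexity can be seen in the immersed curves of Zibrowius [Z]. Lemma 4 is close in spirit to the unoriented skein triangles of Manolescu [M] and Nahm [N].

\heading{Simple triples}

From now on $Y=L$. Its \underline{standard diagram} is the torus $T=\mathbb R^2/\Lambda$, where $\Lambda$ is generated by $(p,0)$ and $(q,1)$. The curves $\alpha$ and $\beta$ are the images of the horizontal and the vertical integer lines. There are $p$ generators, one in each spin$^c$ structure, and $p$ square regions. The simple knots are the knots $K(u,v)$ of this diagram.

The isotopy class of a knot or graph given by base points depends only on the regions which contain them. It is also unchanged if all the base points are translated by the same vector of $\mathbb Z^2$.

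Call a triple \underline{simple} if its spine is isotopic in $L$ to a graph $\Theta(u,v,w)$ of the standard diagram. Such a spine has $r=p$, and its three knots are simple.

\underline{Lemma 7}.
Suppose that $\{\lambda,\rho,\sigma\}$ is a simple triple, that $\tau$ is a nonseparating slope for $\{\lambda,\rho\}$ adjacent to $\sigma$, and that $r(\tau)=p$. Then $\{\lambda,\rho,\tau\}$ is simple.

\underline{Proof}.
Call a nonseparating slope adjacent to $\sigma$ a \underline{neighbor}. We bound the number of neighbors with $r=p$, and then construct that many neighbors whose triples are simple. Since the constructed ones have $r=p$, the slope $\tau$ must be among them.

\underline{Step 1: the correction terms}.
Use the diagram with four base points for $\sigma$ and $\tau$. The spine has $r=p$, so Lemmas 2 and 3 give $n-2\rk W_2=p$. Hence
\[
p\leq r(K(w_1,z_j))\leq p-2\rk Z_{3-j}\qquad(j=1,2).
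\]
Thus $Z_1=Z_2=0$, and $n=r(\tau)=p$.

For each base point $u$, the reduced complex specializes to a complex with $p$ generators which computes $\widehat{HF}(L)$. So $\s_u$ is a bijection from these generators to the spin$^c$ structures, and $\gr_u(x)=d(\s_u(x))$. (Ni and Wu [N,W] use the same relation for Floer simple knots.)

Put $k_j=\s_{z_j}-\s_{w_1}$. By Lemma 2, $\s_{w_2}-\s_{w_1}=k_1+k_2$. Define
\[
h(\s)=d(\s)+d(\s+k_1+k_2)-d(\s+k_1)-d(\s+k_2).
\]
This function is determined by the spine, and does not depend on $\tau$. On the generators of the reduced complex, (2) becomes
\begin{equation}
h(\s_{w_1}(x))=2\varepsilon(x)+\text{constant}.
\end{equation}
So $h$ is constant, or takes exactly two values, which differ by $2$.

\underline{Step 2: counting neighbors}.
We claim that at most two neighbors have $r=p$, and that at most one does if $h$ is not constant.

The neighbors are the images $\tau_j$ of $\tau$ under the powers of the Dehn twist about $\partial\sigma$. To build the diagram for $\tau_j$, use the corresponding image $\delta_j$ of $\delta$. Let $\gamma_j$ be the closed curve formed by $\rho_1$ and the part of $\delta_j$ between its two crossings with $\partial\rho$. Orient it to agree with $\partial\rho$ along $\rho_1$. Since $\gamma_0$ crosses $\partial\sigma$ once, $[\gamma_j]=[\gamma_0]\pm j[\partial\sigma]$, with a fixed sign.

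For $\gamma\in H_1(\partial H)$, put
\[
\chi(\gamma)=(\alpha_1\cdot\partial\lambda)(\alpha_2\cdot\gamma)-(\alpha_2\cdot\partial\lambda)(\alpha_1\cdot\gamma),
\]
with orientations chosen so that $\chi(\partial\rho)=p$. Since $[\partial\sigma]=\pm[\partial\lambda]\pm[\partial\rho]$, we have $\chi(\gamma_j)=\chi(\gamma_0)\pm jp$.

In the diagram for $\tau_j$ the curves $\alpha$ miss $\delta_j$, so $\chi(\gamma_j)$ is the signed number of generators with $\varepsilon=1$. Suppose $r(\tau_j)=p$. By Step 1 the reduced complex has $p$ generators. Their signed number is also $p$, so all are positive. Hence $0\leq\chi(\gamma_j)\leq p$. If $h$ is not constant, then (3) shows that both inequalities are strict. The claim follows.

\underline{Step 3: a trivial loop}.
Now pass to the standard diagram. Write the spine as $\Theta(w_1,z_1,z_2)$ there, keeping the names of its edges.

Suppose first that $z_1$ or $z_2$ lies in the same region as $w_1$. The two corresponding edges form a small unknotted loop. So there is a separating slope $\kappa$, adjacent to $\sigma$, which cuts off an unknotted handle of $H$, and this handle lies in a ball meeting the rest of $H$ only in $\kappa$. Turn the handle over by a half turn, in either direction. This is an isotopy of $L$ which returns $H$, $\lambda$ and $\rho$ to themselves, and acts on slopes by a half twist about $\kappa$. The two directions carry $\sigma$ to two distinct neighbors. Both have simple triples, so Step 2 finishes the proof in this case.

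\underline{Step 4: a subsurface of the torus}.
Suppose that neither $z_1$ nor $z_2$ lies in the region of $w_1$. Regard the base points for the moment as the centers of their regions, and add the point $w_2=z_1+z_2-w_1$. No region contains both a $w$ and a $z$.

In this diagram the differences $\s_{z_j}-\s_{w_1}$ are again $k_1,k_2$, or are $-k_1,-k_2$ if the isotopy has exchanged the two vertices of the spine. The change of sign only translates the argument of $h$. Also $K(z_1,w_2)$ is a translate of $K(w_1,z_2)$, and $\gr_u(x)=d(\s_u(x))$ for every base point $u$. So Step 1 shows that, for a suitable constant $c$, the function
\[
f=\tfrac12(\gr_{w_1}+\gr_{w_2}-\gr_{z_1}-\gr_{z_2})-c
\]
takes only the values $0$ and $1$ on the generators of the standard diagram.

Let $R$ be a region, with corners $x_{\pm\pm}$ labelled by their position relative to its center. If $D$ is a rational domain from $x_{--}$ to $x_{+-}$, then $\pm R-D$ is one from $x_{++}$ to $x_{-+}$. Apply (B) to both domains. With a sign independent of $R$, we get
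\begin{equation}
f(x_{++})+f(x_{--})-f(x_{+-})-f(x_{-+})=\pm\, m(R),
\end{equation}
where $m(R)$ is the number of $w$'s in $R$ minus the number of $z$'s.

Tile $T$ by unit squares centered at the generators, and let $S$ be the union of the tiles on which $f=1$. Equation (4) describes $\partial S$ at the center of $R$. If $m(R)=0$, then $\partial S$ misses the center or passes straight through it. If $|m(R)|=1$, it has a corner there. If $|m(R)|=2$, it has a crossing, which we resolve in either way into two nearby corners. Now $\partial S$ is a union of disjoint simple closed curves with four corners in all. Put the base points at the corresponding corners. The horizontal sides of $\partial S$ miss $\alpha$, and the vertical sides miss $\beta$.

Along a horizontal side, the value of $f$ above minus the value below is a nonzero constant. The left side of (4) is the jump in this difference. So the side has a $w$ at one end and a $z$ at the other. The same is true of a vertical side. A component without corners would be a closed horizontal or vertical line. It would pass straight through the center of every region, which is impossible.

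Thus $\partial S$ is one curve with four corners, or two curves with two corners each. If it is two curves and there was a crossing, then the two corners at that crossing lie on different curves, and the other resolution gives one curve. We are left with the two cases below. In each we find a neighbor $\tau'$ whose triple is simple. Since $f$, and hence $h$, is not constant, Step 2 then gives $\tau=\tau'$. What we have to find is symmetric in $\lambda$ and $\rho$, so we are free to exchange the names $z_1$ and $z_2$.

\underline{Case I: one curve}.
The curve separates $T$, so it bounds a disk $E$. Its corners are $w_1,z_1,w_2,z_2$ in cyclic order. Join the midpoints of the horizontal sides by an unknotted arc $e_\alpha$ in the $\alpha$-ball, and join those of the vertical sides by an unknotted arc $e_\beta$ in the $\beta$-ball. The four midpoints divide $\partial E$ into four quarters, each containing one corner.

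Delete the open quarter containing $w_2$ from $\partial E\cup e_\alpha\cup e_\beta$. What remains of the horizontal sides, together with $e_\alpha$, can be pushed into the $\alpha$-ball to form a cone on $w_1,z_1,z_2$. The same holds on the $\beta$ side. So the remaining graph is $\Theta(w_1,z_1,z_2)$. Similarly, deleting the quarter containing $z_2$ leaves $\Theta(w_1,z_1,w_2)$.

Both graphs are spines of a regular neighborhood of $E\cup e_\alpha\cup e_\beta$, which we may therefore take to be $H$. The disks $\lambda$ and $\rho$ are the cocores of $e_\alpha$ and $e_\beta$, and $\sigma$ is the thickened diagonal $w_1w_2$ of $E$. The second spine is dual to $\lambda$, $\rho$ and the thickened diagonal $z_1z_2$. This last disk meets $\sigma$ in one arc, and is the required neighbor.

\underline{Case II: two curves and no crossings}.
We may suppose that one curve $c_1=a\cup b$ has corners $w_1,z_1$, and that the other curve $c_2=a'\cup b'$ has corners $z_2,w_2$. Here $a,a'$ are horizontal and $b,b'$ are vertical. Orient $a$ from $w_1$ to $z_1$, and $a'$ from $z_2$ to $w_2$. Their signed lengths are congruent mod $p$, because $z_1-w_1=w_2-z_2$. They are disjoint segments of one closed line of length $p$, so their signed lengths are equal.

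Let $J=K(w_1,z_2)$, with halves $J_\alpha$ and $J_\beta$. The graph $J\cup c_1$ has one vertex, at $w_1$. The four germs there lie in a disk transverse to $T$, in the cyclic order $J_\alpha,a,J_\beta,b$. Within this disk the vertex can be split into two trivalent vertices in two ways. The two resulting theta graphs are spines of the same handlebody, and their new edges are dual to adjacent slopes.

Push $a$ into the $\alpha$-ball and $b$ into the $\beta$-ball. This shows that the splitting which pairs $J_\alpha$ with $a$, and $J_\beta$ with $b$, is $\Theta(w_1,z_1,z_2)$, with new edge $w_1$. So the other splitting $\Theta'$ is dual to $\{\lambda,\rho,\tau'\}$ for a neighbor $\tau'$. It remains to identify $\Theta'$.

Since $c_1$ and $c_2$ are disjoint, there is an isotopy $\psi_t$ of $T$ which preserves $c_1$, slides $w_1$ along $a$ to $z_1$, and slides $z_2$ along $a'$ to $w_2$, both at constant speed. Because $a$ and $a'$ have the same signed length, there is a path $\theta_t$ of horizontal translations which moves these two points in exactly the same way. The isotopy $\theta_t^{-1}\psi_t$ fixes both points. So $\psi_1$ and $\theta_1$ are isotopic relative to them.

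The halves of $J$ are push-offs of arcs in $T$ which miss $\alpha$ and $\beta$ respectively, and $\theta_1$ preserves $\alpha$ and $\beta$. Hence $\psi_t$ extends to an isotopy of $L$ carrying $J\cup c_1$ to $K(z_1,w_2)\cup c_1$. It carries the germ of $a$ at $w_1$ to the germ of $b$ at $z_1$, and the germ of $b$ at $w_1$ to the germ of $a$ at $z_1$. So it carries $\Theta'$ to the splitting which pairs the $\alpha$-half of $K(z_1,w_2)$ with $a$ and the $\beta$-half with $b$. That graph is $\Theta(z_1,w_1,w_2)$. Thus $\{\lambda,\rho,\tau'\}$ is simple. Q.E.D.

\heading{The proof of Theorem 1}

Since the exterior of $K$ has a genus two splitting, $K=K(\tau)$ for a nonseparating disk $\tau$ in one handlebody $H$ of a genus two splitting of $L$. By Bonahon and Otal [B,O], this splitting is a stabilization of the genus one splitting. So $H$ is a regular neighborhood of a core of one of the two solid tori with a small unknotted loop attached. It has a spine $\Theta(u,u',v)$, where $u,u'$ lie in one region of the standard diagram and $v$ lies in an adjoining region. Let $t_1$ be the simple triple dual to this spine.

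If $\tau\in t_1$, we are done. Otherwise, choose a shortest sequence of triples $t_1,\dots,t_m$ such that consecutive ones share an edge and $\tau\in t_m$. This is a strip. One end is $\tau$ and the other belongs to $t_1$, so $r=p$ at both ends. Since $r\geq p$ everywhere, Theorem 3 and Lemma 1 show that $r=p$ at every vertex of the strip.

Suppose that $t_i=\{\lambda,\rho,\sigma\}$ is simple, and write $t_{i+1}=\{\lambda,\rho,\sigma'\}$. Lemma 6 joins $\sigma$ to $\sigma'$ by a sequence of nonseparating slopes, each adjacent to the next and each with $r=p$. Applying Lemma 7 along this sequence shows that $t_{i+1}$ is simple. By induction $t_m$ is simple, and so $K(\tau)$ is a simple knot. Q.E.D.

In higher genus the corresponding complex is not built from strips, and Lemma 1 has no evident replacement. By Theorem 1, the conjecture of Baker, Grigsby and Hedden is now equivalent to an affirmative answer to the following.

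\underline{Question}.
Does every Floer simple knot in a lens space have tunnel number at most one?

\bigskip
\underline{References}.

{\small\setlength{\parindent}{0pt}

[Ba] K. Baker, Small genus knots in lens spaces have small bridge number, Algebr. Geom. Topol. 6 (2006).

[B,G,H] K. Baker, J. E. Grigsby and M. Hedden, Grid diagrams for lens spaces and combinatorial knot Floer homology, Int. Math. Res. Not. (2008).

[B,S] J. Baldwin and S. Sivek, Fixed points of spherical L-space braids, arXiv:2612.25032.

[Be] J. Berge, Some knots with surgeries yielding lens spaces, arXiv:1802.09722.

[B,O] F. Bonahon and J.-P. Otal, Scindements de Heegaard des espaces lenticulaires, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

[C,M] S. Cho and D. McCullough, The tree of knot tunnels, Geom. Topol. 13 (2009).

[C,G,L,S] M. Culler, C. Gordon, J. Luecke and P. Shalen, Dehn surgery on knots, Ann. of Math. 125 (1987).

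[G] J. Greene, The lens space realization problem, Ann. of Math. 177 (2013).

[G,L,L] J. Greene, S. Liang and J. Luecke, Genus zero simple knots, arXiv:2611.13440.

[G,W] J. E. Grigsby and S. Wehrli, On the colored Jones polynomial, sutured Floer homology, and knot Floer homology, Adv. Math. 223 (2010).

[H] M. Hedden, On Floer homology and the Berge conjecture on knots admitting lens space surgeries, Trans. Amer. Math. Soc. 363 (2011).

[J1] A. Juh\'asz, Holomorphic discs and sutured manifolds, Algebr. Geom. Topol. 6 (2006).

[J2] A. Juh\'asz, Floer homology and surface decompositions, Geom. Topol. 12 (2008).

[J3] A. Juh\'asz, The sutured Floer homology polytope and taut depth-one foliations, Geom. Topol. 14 (2010).

[L,L] D. Lee and R. Lipshitz, Covering spaces and $\mathbb Q$-gradings on Heegaard Floer homology, J. Symplectic Geom. 6 (2008).

[L,M,P] T. Li, Y. Moriah and T. Pinsky, Tunnel number one knots satisfy the Berge conjecture, arXiv:1701.01421.

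[M] C. Manolescu, An unoriented skein exact triangle for knot Floer homology, Math. Res. Lett. 14 (2007).

[N] G. Nahm, An unoriented skein exact triangle in unoriented link Floer homology, preprint (2025).

[N,W] Y. Ni and Z. Wu, Heegaard Floer correction terms and rational genus bounds, Adv. Math. 267 (2014).

[O,S1] P. Ozsv\'ath and Z. Szab\'o, Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary, Adv. Math. 173 (2003).

[O,S2] P. Ozsv\'ath and Z. Szab\'o, Holomorphic disks and knot invariants, Adv. Math. 186 (2004).

[O,S3] P. Ozsv\'ath and Z. Szab\'o, On knot Floer homology and lens space surgeries, Topology 44 (2005).

[R] J. Rasmussen, Lens space surgeries and L-space homology spheres, arXiv:0710.2531.

[R,R] J. Rasmussen and S. D. Rasmussen, Floer simple manifolds and L-space intervals, Adv. Math. 322 (2017).

[Z] C. Zibrowius, Peculiar modules for 4-ended tangles, J. Topol. 13 (2020).
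\par}

\end{document}
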